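\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tg}{\tilde\gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}

\title[Complements and multiplicities of simple geodesics]{Complements and multiplicities of simple closed geodesics on hyperbolic surfaces}
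\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every finite-type hyperbolic surface $X$, the isometry type of the complement $X\setminus\gamma$ determines a simple closed geodesic $\gamma$ up to boundedly many possibilities. We also bound, by a single constant, the simple-length multiplicities of all the one-holed tori and four-holed spheres embedded in $X$. This constant is absolute when $X$ has integer traces. In particular, the finiteness part of Rivin's conjecture holds in complexity one. The same method bounds the fibers of the Markoff equation and of all its Gyoda--Matsushita generalizations.

The proof attaches to a long simple geodesic an algebraic number which is exponentially close to $1$ but different from $1$. On a once-punctured torus, this number measures a corner of the stable-norm ball. If many geodesics had the same complement, its height would be too small for Liouville's inequality. The height bound uses the joint radical inequality, a case of Vojta's conjecture proved in a recent preprint of OpenAI.
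\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete connected orientable hyperbolic surface with finitely generated nonabelian fundamental group. Its ends, if any, are cusps or funnels, and we call both \emph{holes}. A \emph{curve} is an unoriented nonperipheral simple closed geodesic. Put
$$
m_X(L)=\#\{\gamma:\gamma\text{ is a curve on }X\text{ and }\ell_X(\gamma)=L\}.
$$

\subsection*{Simple-length multiplicity.}
Rivin conjectured that $\sup_Lm_X(L)$ is finite, and moreover bounded in terms of the topology of $X$; see \cite{Sch} and \cite[Conjecture 1.2]{GMS}. For once-punctured tori, Schmutz Schaller proposed the bound $6$ \cite{Sch,MP}. On the modular torus, that bound is equivalent to the Frobenius unicity conjecture for Markoff numbers \cite{Fro}.

McShane and Parlier \cite{MP} showed that a Baire-generic surface has no multiplicities at all. Much less is known about an individual surface. For a once-punctured torus, Doan, Li and Nguyen \cite{DLN} estimated the corners of the McShane--Rivin norm ball \cite{MR} and obtained
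$$
m_X(L)\le C_X(\log L)^2 .
$$
In the other direction, Gaster, Mart\'inez-Granado and Simon \cite{GMS} found multiplicities exponential in $n$ on the principal congruence surfaces $X(n)$. They point out that finiteness was not known even for the modular torus.

\subsection*{Curves and their complements.}
Write $X_\gamma$ for the surface with geodesic boundary obtained by cutting $X$ along $\gamma$. The finiteness problem splits into two questions. How many isometry types of $X_\gamma$ occur for a given length? How many curves give the same isometry type?

On a one-holed torus or a four-holed sphere, the surfaces of \emph{complexity one}, the first question is trivial, because $X_\gamma$ is a union of pairs of pants. There the second question is the whole problem. We answer the second question for surfaces of every topological type.

\section*{Result statements}

\begin{theorem}\label{thm:complement}
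For every $X$ there is a constant $C_X$ such that, for every curve $\gamma$ on $X$,
$$
\#\{\gamma':X_{\gamma'}\text{ is isometric to }X_\gamma\}\le C_X .
$$
\end{theorem}

Thus a full Fenchel--Nielsen twist along a curve, however long, passes through the point $X$ of moduli space a bounded number of times.

A surface of higher complexity contains infinitely many subsurfaces of complexity one, with arbitrarily long boundaries. Our second result treats all of them at once.

\begin{theorem}\label{thm:length}
For every $X$ there is a constant $C_X$ such that
$$
m_W(L)\le C_X
$$
for every $L>0$ and every essential one-holed torus or four-holed sphere $W\subset X$, including $W=X$. If all traces of the Fuchsian group of $X$ are rational integers, then $C_X$ can be taken to be an absolute constant.
\end{theorem}

For once-punctured tori this removes the factor $(\log L)^2$ from the multiplicity bound of \cite{DLN}. The last assertion applies to all the surfaces $X(n)$, so the large multiplicities of \cite{GMS} cannot be concentrated in a subsurface of complexity one.

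All our results rest on one recent input, the joint radical inequality (Theorem~\ref{thm:jri}). It is the case of Vojta's conjecture \cite[Conjecture 2.3]{Voj} concerning products of thrice-punctured lines. We quote it from OpenAI's preprint and Lean formalization \cite{OAI1,OAI2} and do not reprove it. Its use here was suggested by Radomskii \cite{Rad}, who derived from it the Cilleruelo--Granville conjecture on lattice points in short arcs. The passage from points of a conic to solutions of $z+(1-z)=1$ in Section~\ref{sec:interpolation} follows his argument.

The geometric idea is as follows. Twist $X$ by $s$ along a curve $\gamma$ of length $L$. The squared trace of a closed geodesic $\beta$ becomes a Laurent polynomial $\sum_{j=-q}^qc_je^{js}$, and
$$
c_qc_{-q}=\prod_{k=1}^q\cosh^4(d_k/2),
$$
where the $d_k$ are the distances between successive lifts of $\gamma$ crossed by $\beta$. This extends the identity $A_+A_-=\coth^2(L/2)$ with which \cite{DLN} computes the rational corners. We find a geodesic $\beta$ much shorter than $\gamma$ for which all the $d_k$ are exponentially small in $L$. If many twists reproduce $X$, the Laurent polynomial takes many values of small height. Interpolation then shows that $c_qc_{-q}$ has small height as well, which is impossible for a number so close to $1$.

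\subsection*{Markoff-fiber estimates}
For integers $k_1,k_2,k_3\ge0$, Gyoda and Matsushita \cite{GM} introduced the equation
\begin{equation}\label{eq:markoff}
x^2+y^2+z^2+k_1yz+k_2zx+k_3xy=(3+k_1+k_2+k_3)xyz .
\end{equation}
Polylogarithmic bounds for its fibers were anticipated in \cite{DLN}.

\begin{theorem}\label{thm:markoff}
There is an absolute constant $C$ with the following property. For each $(k_1,k_2,k_3)$ and all but finitely many $m$, equation \eqref{eq:markoff} has at most $C$ positive integer solutions with largest entry $m$.
\end{theorem}

\begin{corollary}
The number of Markoff triples with a given largest entry is bounded.
\end{corollary}

We do not compute our constants, and we do not reach the unicity conjecture. That conjecture has been checked by computer up to $10^{500000}$ \cite{TZ}, and its analogue for polynomials in characteristic zero is proved in \cite{Yan}.

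\section*{Organization of the paper}
Section~\ref{sec:prelim} covers heights, the reduction to algebraic surfaces, and twists. Section~\ref{sec:interpolation} proves the interpolation estimate. Section~\ref{sec:local} combines it with the corner identity to bound the number of small twists that reproduce $X$. Section~\ref{sec:counting} deduces the three theorems, and Section~\ref{sec:further} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

This section states the arithmetic input and reduces the counting of curves to the counting of twists.

\textbf{Convention.} We write $X=G\backslash\HH$, where $G\subset\SL_2(\R)$ contains $-I$. The translation length of $g\in G$ is $\ell(g)$; it is zero when $g$ is not hyperbolic. Isometries may reverse orientation.

\subsection{Heights and the joint radical inequality}
For a place $v$ of a number field $K$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. The height of $x\in K$ is
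$$
h(x)=\sum_vn_v\log^+|x|_v .
$$
We use its elementary properties freely; see \cite[Chapters 1 and 2]{BG}. If $K\subset\R$ and $x\ne1$, Liouville's inequality reads
\begin{equation}\label{eq:liouville}
\log|x-1|\ge-[K:\Q]\,\bigl(h(x)+\log2\bigr).
\end{equation}

For a finite place $v$ with uniformizer $\varpi_v$, put $\deg v=-n_v\log|\varpi_v|_v$. For $z\in(K\setminus\{0,1\})^r$, let $\rad(z)$ be the sum of $\deg v$ over the finite places at which some $z_j$ or some $1-z_j$ is not a unit. Each such place is counted once.

\begin{theorem}[Joint radical inequality \cite{OAI1,OAI2}]\label{thm:jri}
Let $K$ be a number field, $r\ge1$ and $\theta>0$. There are a nonzero polynomial $\Phi\in K[t_1,\dots,t_r]$ and a constant $C$ such that
$$
(1-\theta)\sum_{j=1}^rh(z_j)\le\rad(z)+C
$$
for every $z\in(K\setminus\{0,1\})^r$ with $\Phi(z)\ne0$.
\end{theorem}

The case $K=\Q$ is also stated in \cite[(1.2)]{Rad}. It suffices for Theorem~\ref{thm:markoff} and for all surfaces with integer traces.

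\subsection{Arithmetic bounds on traces}

\begin{definition}
Let $\fa=(K,S,A)$, where $K\subset\R$ is a number field, $S$ is a finite set of places containing the archimedean ones, and $A\ge1$. The surface $X$ is \emph{$\fa$-bounded} if every $g\in G$ has $\tr g\in K$ and
$$
|\tr g|_v\le1\quad(v\notin S),\qquad |\tr g|_v\le e^{A(\ell(g)+1)}\quad(v\in S).
$$
\end{definition}

This property is invariant under isometries and passes to covers. Every surface with integer traces is $(\Q,\{\infty\},1)$-bounded.

\begin{lemma}[Specialization]\label{lem:special}
For every $X$ there are a triple $\fa$, an $\fa$-bounded surface $X'$, and a homeomorphism $X\to X'$ such that any two free homotopy classes of equal length on $X$ have equal length on $X'$.
\end{lemma}

\begin{proof}
Lift the holonomy of $X$ to $\SL_2(\R)$, and let $\Lambda$ be the finitely generated $\Q$-algebra generated by its matrix entries. The homomorphisms $\Lambda\to\R$ form a real algebraic set defined over $\Q$. By the Tarski--Seidenberg theorem, those with algebraic values are dense in this set. Apply one that is close to the inclusion.

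We obtain a nearby representation into $\SL_2(K)$, for a number field $K\subset\R$, which satisfies every relation $\tr g=\pm\tr g'$ or $\tr g=\pm2$ valid on $X$. In particular, parabolics stay parabolic. By the stability of geometrically finite groups \cite{Mar}, the new representation uniformizes a marked surface $X'$ of the same type.

Choose $S$ so that the generators are integral outside $S$. It remains to bound traces at $v\in S$. Removing cusp neighborhoods from the convex core of $X'$ leaves a compact set. A closed geodesic of length $\ell$ can be cut, at points of this set, into $O(\ell+1)$ arcs, each of which has length at most $1$ or is a single cusp excursion. Hence, up to sign and conjugacy, its holonomy is a product of $O(\ell+1)$ factors. Each factor belongs to a fixed finite set, or is a power $g_0^n$ of one of finitely many parabolics. In the second case $\log|n|=O(1+\ell')$, where $\ell'$ is the length of the excursion. Up to sign, the entries of $g_0^n$ are affine functions of $n$. Submultiplicativity of the operator norm at $v$ now bounds the trace by $e^{O(\ell+1)}$.
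\end{proof}

An isometry $X_\gamma\to X_{\gamma'}$ matches loops of equal length. These equalities persist on $X'$, and each component of a complement is determined by its marked length spectrum. So $X'_\gamma$ and $X'_{\gamma'}$ are isometric too. It is therefore enough to prove Theorems~\ref{thm:complement} and~\ref{thm:length} for $\fa$-bounded surfaces.

\subsection{Twists and return times}
Let $\gamma$ be a curve of length $L$, and let $X_s$ be the surface obtained by a left twist of length $s\in\R$ along $\gamma$. We recall the standard description of its holonomy; see \cite{Ker}.

Fix a component $\Omega$ of the complement of the lifts of $\gamma$ in $\HH$. For $g\in G$, let $\tg_1,\dots,\tg_q$ be the lifts separating $\Omega$ from $g\Omega$, in order, each oriented to point left as seen from $\Omega$. Let $T_k(s)\in\SL_2(\R)$ be the one-parameter group of translations by $s$ along $\tg_k$. Then
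\begin{equation}\label{eq:twist}
g\longmapsto g_s=T_1(s)\cdots T_q(s)\,g
\end{equation}
is an isomorphism from $G$ onto a group uniformizing $X_s$, and
\begin{equation}\label{eq:twistlength}
\ell(g_s)\le\ell(g)+q|s| .
\end{equation}
We call $s$ a \emph{return time} of $\gamma$ if $X_s$ is isometric to $X$, with markings ignored.

\begin{lemma}\label{lem:global}
Let $\mathcal F$ be a family of curves of length $L$ on $X$ with pairwise isometric complements. Suppose that each of them has at most $N$ return times in $[-L/n,L/n]$, where $n\ge1$ is an integer. Then
$$
\#\mathcal F\le2nN\cdot\#\Isom(X).
$$
\end{lemma}

\begin{proof}
Identify all the complements with one surface $Z$. Each $\gamma\in\mathcal F$ then gives a gluing isometry $\sigma_\gamma$ from the first boundary circle of $Z$ to the second. The isometries between these two circles form two circles of length $L$, on which twisting acts by rotation. Divide them into $2n$ arcs of length $L/n$.

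If an arc contains $\sigma_\gamma$, then every $\sigma_{\gamma'}$ in that arc differs from $\sigma_\gamma$ by a return time of $\gamma$ in $[-L/n,L/n]$. So at most $2nN$ gluings occur. If $\sigma_\gamma=\sigma_{\gamma'}$, an isometry of $X$ carries $\gamma$ to $\gamma'$.
\end{proof}

By Hurwitz's bound, $\#\Isom(X)$ is bounded in terms of the topology of $X$.

\section{The interpolation estimate}\label{sec:interpolation}

We now bound the extreme coefficients of a Laurent polynomial in terms of its values on a large set. A single choice of interpolation nodes would introduce large denominators, so we choose the nodes separately at each place. The joint radical inequality guarantees that well-separated nodes exist at most places.

\begin{definition}
Let $F/K$ be an extension of number fields of degree at most $2$. A finite set $E\subset F^*$ is \emph{$H$-admissible} if there is a set $\Sigma$ of finite places of $K$ such that:
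\begin{itemize}
\item $\sum_{v\in\Sigma}\deg v\le H$, and $F/K$ is unramified at the finite places outside $\Sigma$;
\item every quotient $\zeta$ of two elements of $E$ satisfies $\zeta+\zeta^{-1}\in K$ and $h(\zeta)\le H$, and is a unit at all finite places not above $\Sigma$.
\end{itemize}
\end{definition}

\begin{proposition}[Extreme coefficients]\label{prop:interp}
Given $K$, an integer $q\ge1$ and $\epsilon>0$, there is $N$ with the following property. Let $E\subset F^*$ be $H$-admissible, with $\#E\ge N$ and $H\ge N$. Then there are numbers $\delta_w\ge0$, indexed by the places of $F$, such that $\sum_wn_w\delta_w\le\epsilon H$ and
$$
|c_qc_{-q}|_w\le e^{\delta_w}\max_{\eta\in E}|f(\eta)|_w^2
$$
for every $w$ and every $f(\eta)=\sum_{j=-q}^qc_j\eta^j$ with coefficients in $F$.
\end{proposition}

\begin{proof}
Assume $\#E>2q$, and put
$$
\rho_w(\eta,\eta')=\frac{|\eta-\eta'|_w}{\max\{|\eta|_w,|\eta'|_w\}} .
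$$
Let $\kappa_w$ be the least $\kappa\ge0$ for which $E$ contains $2q+1$ points with pairwise $\rho_w\ge e^{-\kappa}$. It vanishes for all but finitely many $w$.

\textbf{Step 1: interpolation.} Take such points $\eta_0,\dots,\eta_{2q}$, ordered by increasing $|\cdot|_w$. Lagrange's formula for the polynomial $\eta^qf(\eta)$ gives
$$
c_q=\sum_i\frac{\eta_i^qf(\eta_i)}{\prod_{j\ne i}(\eta_i-\eta_j)} .
$$
For each $i$, all $2q$ numbers $\max\{|\eta_i|_w,|\eta_j|_w\}$ with $j\neq i$ are at least $|\eta_i|_w$, and at least $q$ of them are at least $|\eta_q|_w$. Hence
$$
|c_q|_w\le C_we^{2q\kappa_w}|\eta_q|_w^{-q}\max_E|f|_w ,
$$
where $C_w=2q+1$ for archimedean $w$ and $C_w=1$ otherwise. Inversion preserves $\rho_w$, so the same bound holds for $c_{-q}$ with $|\eta_q|_w^{q}$ in place of $|\eta_q|_w^{-q}$. We may therefore take
\begin{equation}\label{eq:delta}
\delta_w=4q\kappa_w+2\log C_w .
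\end{equation}

\textbf{Step 2: clusters.} Put $\kappa'_w=\kappa_w$ for finite $w$ and $\kappa'_w=\max\{\kappa_w-\log4,0\}$ for archimedean $w$. Write
$$
\mathcal K=\sum_wn_w\kappa'_w,\qquad \prox_w(\zeta)=\log^+\frac1{|\zeta-1|_w}.
$$
We claim that there is $E_w\subset E$ with
\begin{equation}\label{eq:cluster}
\#E_w\ge\frac{\#E}{2q},\qquad \prox_w(\eta/\eta')\ge\kappa'_w\quad\text{for all }\eta,\eta'\in E_w .
\end{equation}
If $\kappa'_w=0$, take $E_w=E$. Otherwise put $x=e^{-\kappa_w}$. By the minimality of $\kappa_w$, a maximal subset of $E$ with pairwise $\rho_w>x$ has at most $2q$ points. One of them, say $\eta_*$, satisfies $\rho_w(\eta,\eta_*)\le x$ for at least $\#E/(2q)$ points $\eta$. Let these points form $E_w$.

For finite $w$, the ultrametric inequality gives $|\eta/\eta'-1|_w\le x$ on $E_w$. For archimedean $w$ we have $x<1/4$, so $|\eta/\eta_*|_w\in[3/4,4/3]$ and $|\eta/\eta'-1|_w\le4x$ on $E_w$. This proves \eqref{eq:cluster}.

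\textbf{Step 3: a random tuple.} Fix an integer $r>8q^2$, and take $\Phi$ from Theorem~\ref{thm:jri} with $\theta=1/r$. Choose $r$ pairs in $E\times E$ independently and uniformly. Let $\zeta_j$ be the quotient of the $j$th pair, and put
$$
z_j=\frac{(\zeta_j+1)^2}{4\zeta_j}\in K,\qquad\text{so that}\qquad z_j-1=\frac{(\zeta_j-1)^2}{4\zeta_j}.
$$
Call the choice \emph{good} if $\Phi(z)\prod_jz_j(1-z_j)\ne0$. The $z_j$ are independent, and each takes any given value with probability at most $2/\#E$. By the Schwartz--Zippel argument, the choice fails to be good with probability at most $2(\deg\Phi+2r)/\#E$. For large $N$ this is at most $1/(8q^2)$.

Let $\nu_w\le r$ be the number of chosen pairs that lie in $E_w\times E_w$. Its expectation is at least $r/(4q^2)$, of which the choices that are not good contribute at most $r/(8q^2)$. Hence some good choice satisfies
\begin{equation}\label{eq:saving}
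\sum_wn_w\nu_w\kappa'_w\ge\frac r{8q^2}\,\mathcal K .
\end{equation}
Fix such a choice.

\textbf{Step 4: the radical.} Suppose that $v\notin\Sigma$ does not divide $2$ and contributes to $\rad(z)$. At each $w\mid v$ the $\zeta_j$ are units, so some $\zeta_j\pm1$ lies in the maximal ideal. Since $v$ is unramified, this ideal is generated by $\varpi_v$. Therefore
$$
\rad(z)\le H+\log2+\sum_wn_w\Bigl(\sum_j\prox_w(-\zeta_j)+\max_j\prox_w(\zeta_j)\Bigr).
$$
By \eqref{eq:cluster},
$$
\max_j\prox_w(\zeta_j)\le\sum_j\prox_w(\zeta_j)-(\nu_w-1)\kappa'_w .
$$
The product formula gives $\sum_wn_w\prox_w(\pm\zeta_j)=h(\zeta_j\mp1)\le h(\zeta_j)+\log2$. Together with \eqref{eq:saving}, these estimates give
$$
\rad(z)\le H+2\sum_jh(\zeta_j)-\Bigl(\frac r{8q^2}-1\Bigr)\mathcal K+O(r).
$$
On the other hand, $h(z_j)=2h(\zeta_j)+O(1)$ and $h(\zeta_j)\le H$. So Theorem~\ref{thm:jri} gives
$$
\rad(z)\ge2\sum_jh(\zeta_j)-2H-O_{K,r}(1).
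$$
For large $H$ it follows that $\bigl(r/(8q^2)-1\bigr)\mathcal K\le4H$. By \eqref{eq:delta},
$$
\sum_wn_w\delta_w\le4q(\mathcal K+\log4)+2\log(2q+1).
$$
This is at most $\epsilon H$ once $r$ is large in terms of $q$ and $\epsilon$, and $N$ is then chosen large. None of these choices depends on $F$.
\end{proof}

\section{The corner identity and the local return estimate}\label{sec:local}

In this section we bound the number of small return times of a curve. The geometric hypothesis is that many strands of the curve run very close together.

\begin{definition}
Let $\gamma$ be a curve of length $L$ and let $M\ge2$ be an integer. An \emph{$M$-comb} for $\gamma$ is a geodesic segment in $\HH$ of length at most $L/M$ that meets exactly $M+1$ lifts $\tg_0,\dots,\tg_M$ of $\gamma$, listed in order. Its \emph{gap} is $\max_kd(\tg_{k-1},\tg_k)$.
\end{definition}

Here $d$ is the distance between the complete geodesics, which is usually attained far from the comb. It is positive, because $\gamma$ is simple and closed.

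\subsection{Return times are admissible}

\begin{lemma}\label{lem:admissible}
For each $\fa=(K,S,A)$ there is a constant $C_\fa\ge1$ with the following property. Let $X$ be $\fa$-bounded, let $\gamma$ be a curve of length $L\ge1$ that has a comb, and put $F=K(e^{L/2})$. Then any finite set of numbers $e^s$, with $s$ a return time in $[-L,L]$, is a $C_\fa L$-admissible subset of $F^*$.
\end{lemma}

\begin{proof}
Let $U,P,V\in G$ be translations of length $L$ along $\tg_0,\tg_1,\tg_2$, and let $\Omega$ be the complementary region between $\tg_0$ and $\tg_1$. Put $\lambda=e^{L/2}$ and $t=\lambda+\lambda^{-1}\in K$. We may conjugate so that $P=\diag(\lambda,\lambda^{-1})$ and the translation along $\tg_1$ is $T(s)=\diag(e^{s/2},e^{-s/2})$. By \eqref{eq:twist},
$$
U_s=U,\qquad P_s=P,\qquad V_s=T(s)VT(-s).
$$
The off-diagonal entries $u_{ij},v_{ij}$ of $U,V$ are nonzero, since distinct lifts have no common endpoint. With $\Delta=\lambda-\lambda^{-1}$, define
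\begin{align*}
\xi(s)&=-\tr\bigl((P-\lambda)U(P-\lambda^{-1})V_s\bigr)=\Delta^2u_{21}v_{12}\,e^{s},\\
\xi^*(s)&=-\tr\bigl((P-\lambda^{-1})U(P-\lambda)V_s\bigr)=\Delta^2u_{12}v_{21}\,e^{-s}.
\end{align*}
Then $R=\xi(s)\xi^*(s)$ is nonzero and independent of $s$. Expanding,
$$
\xi(s)=\lambda\tr(UPV_s)+\lambda^{-1}\tr(PUV_s)-\tr(PUPV_s)-\tr(UV_s),
$$
and $\xi^*(s)$ is obtained by exchanging $\lambda$ and $\lambda^{-1}$.

Let $s\in[-L,L]$ be a return time, so that $X_s$ is $\fa$-bounded. Each of $P,U,V_s$ moves the point where the comb meets $\tg_1$ by at most $4L$. Hence the four traces above are $S$-integers of $K$ of height $O_\fa(L)$. Also $\lambda$ has height $O_\fa(L)$ and is a unit outside $S$. Thus $\xi(s)$ and $\xi^*(s)$ lie in $F$, are integral outside $S$, and have height $O_\fa(L)$.

If $s'$ is another such return time, then $\zeta=e^{s-s'}$ satisfies
$$
\zeta=\frac{\xi(s)}{\xi(s')},\qquad
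\zeta+\zeta^{-1}=\frac{\xi(s)\xi^*(s')+\xi(s')\xi^*(s)}R .
$$
Both $R$ and the last numerator are symmetric in $\lambda$ and $\lambda^{-1}$, so they lie in $K$. Taking $s'=0$ shows that $e^s\in F$.

Let $\Sigma$ consist of the finite places that belong to $S$ or divide $R(t^2-4)$. Its total degree is $O_\fa(L)$. Outside $\Sigma$, the extension $F/K$ is unramified, and each $\xi(s)$ is a unit because it divides $R$.
\end{proof}

\subsection{The corner identity}

\begin{lemma}\label{lem:corner}
Let a geodesic segment cross geodesics $\tg_0,\dots,\tg_q$ in this order, with $d_k=d(\tg_{k-1},\tg_k)>0$. Orient them all to point to the left of the segment, and let $T_k(s)$ be the translation by $s$ along $\tg_k$. If $g\in\SL_2(\R)$ carries $\tg_0$ to $\tg_q$ preserving orientations, then
$$
\tr^2\bigl(T_1(s)\cdots T_q(s)g\bigr)=\sum_{j=-q}^qc_je^{js},
\qquad
c_qc_{-q}=\prod_{k=1}^q\cosh^4\frac{d_k}2 .
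$$
\end{lemma}

\begin{proof}
Choose vectors $u_k,v_k\in\R^2$ representing the forward and backward endpoints of $\tg_k$, with $\det(u_k,v_k)=1$ and $(u_q,v_q)=(gu_0,gv_0)$. Then
$$
T_k(s)x=e^{s/2}\det(x,v_k)\,u_k+e^{-s/2}\det(u_k,x)\,v_k .
$$
So the trace is a linear combination of $e^{qs/2},e^{(q-2)s/2},\dots,e^{-qs/2}$. Multiplying the rank-one operators shows that its first and last coefficients are
$$
a_+=\prod_{k=1}^q\det(u_k,v_{k-1}),\qquad a_-=\prod_{k=1}^q\det(u_{k-1},v_k).
$$
The number $\det(u_k,v_{k-1})\det(u_{k-1},v_k)$ is unchanged by the action of $\SL_2(\R)$ and by rescaling either pair $(u,v)$ to $(cu,c^{-1}v)$. To compute it, we may take $(u_{k-1},v_{k-1})$ to be the standard basis and $(u_k,v_k)$ to be the columns of
$$
\begin{pmatrix}\cosh(d_k/2)&\pm\sinh(d_k/2)\\ \pm\sinh(d_k/2)&\cosh(d_k/2)\end{pmatrix},
$$
the translation along the common perpendicular. The result is $\cosh^2(d_k/2)$. Finally, $c_{\pm q}=a_\pm^2$.
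\end{proof}

For two curves meeting once on a once-punctured torus, we have $q=1$ and $\cosh(d_1/2)=\coth(L/2)$. This recovers the corner formula of \cite{DLN}.

\subsection{Few small return times}

\begin{proposition}[Local return estimate]\label{prop:local}
For each $\fa$ there is $D\ge1$, and for each $\fa$ and $M\ge2$ there is $N=N(\fa,M)$, such that the following holds. Let $X$ be $\fa$-bounded, and let $\gamma$ be a curve of length $L\ge N$ with an $M$-comb of gap at most $e^{-DL/M}$. Then $\gamma$ has at most $N$ return times in $[-L/M^2,L/M^2]$.
\end{proposition}

It will be essential that $D$ does not depend on $M$.

\begin{proof}
Put
$$
D_0=1+20A\cdot\#S,\qquad D=2[K:\Q](D_0+1).
$$
Let $N\ge M$ be large. Suppose that the interval contains $N$ return times $s$, and let $E$ be the set of the corresponding numbers $e^s$.

We first find a short transverse loop. Orient the lifts $\tg_k$ to point to the left of the comb, and let $o_k$ be the point where the comb meets $\tg_k$. The unit tangent vectors to the $\tg_k$ at the $o_k$ project to $M+1$ unit tangent vectors to $\gamma$. The unit tangent vectors to $\gamma$ form two circles of length $L$. So two of our vectors, with indices $a<b$, lie on the same circle at distance at most $2L/M$. Hence some $g\in G$ carries $\tg_a$ to $\tg_b$, preserves their orientations, and satisfies $d(go_a,o_b)\le2L/M$. In particular $\ell(g)\le3L/M$.

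Let $\Omega$ be the complementary region just after $\tg_a$. The lifts separating $\Omega$ from $g\Omega$ are $\tg_{a+1},\dots,\tg_b$. Put $q=b-a\le M$. By Lemma~\ref{lem:corner}, $\tr^2g_s=f(e^s)$ for a Laurent polynomial $f=\sum_{j=-q}^qc_j\eta^j$ with
$$
\Xi=c_qc_{-q}=\prod_{k=a+1}^b\cosh^4\frac{d(\tg_{k-1},\tg_k)}2 .
$$
Since $0<\log\cosh^4(d/2)\le d^2/2$ for $d>0$, for large $L$ we have
\begin{equation}\label{eq:close}
0<\Xi-1\le Me^{-2DL/M}<e^{-DL/M}.
\end{equation}

We next bound the height of $\Xi$. For $e^s\in E$, inequality \eqref{eq:twistlength} gives $\ell(g_s)\le4L/M$. As $X_s$ is $\fa$-bounded and $L\ge M$, the value $f(e^s)$ is an $S$-integer of $K$ with
$$
|f(e^s)|_v\le e^{10AL/M}\qquad(v\in S).
$$
By Lemma~\ref{lem:admissible}, $E$ is a $C_\fa L$-admissible subset of $F^*$. For $N>2M$, interpolation shows that the coefficients of $f$ lie in $F$. Take $N$ large enough for Proposition~\ref{prop:interp} to apply with $\epsilon=1/(C_\fa M)$ and every $q\le M$. Summing its conclusion over the places of $F$ gives
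$$
h(\Xi)\le\frac LM+\#S\cdot\frac{20AL}M=\frac{D_0L}M .
$$
Liouville's inequality \eqref{eq:liouville}, applied in $F$, now yields $|\Xi-1|\ge e^{-DL/M}$. This contradicts \eqref{eq:close}.
\end{proof}

\section{Curve counting and proofs of the theorems}\label{sec:counting}

In view of Lemma~\ref{lem:global} and Proposition~\ref{prop:local}, the two geometric theorems reduce to the construction of combs.

\subsection{Combs on a fixed surface}

\begin{lemma}\label{lem:comb}
Given $X$ and $D\ge1$, there are $M_*$ and $L_*$ such that every curve of length $L\ge L_*$ has an $M$-comb of gap at most $e^{-DL/M}$, for some $M$ with $2\le M\le M_*$.
\end{lemma}

\begin{proof}
We may assume that $X$ is not a pair of pants. Fix a finite filling collection of curves. By compactness of the space of projective measured laminations \cite{FLP}, there is $c_1>0$ such that every curve $\gamma$ of length $L$ meets some member $\alpha$ of the collection in $n\ge c_1L$ points. Choose $c_2>0$ so that, for every member $\alpha$, distinct lifts of $\alpha$ are at least $c_2$ apart.

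The curve $\gamma$ cuts $\alpha$ into $n$ disjoint essential arcs of $X_\gamma$. They fall into at most $J=3|\chi(X)|$ isotopy classes. Consider a class containing $m$ arcs. These arcs lift to arcs joining one and the same pair of lifts $\tg,\tg'$ of $\gamma$, and the lifted arcs lie on distinct lifts of $\alpha$. Hence $\tg$ contains two points, at least $(m-1)c_2$ apart, which are both within $\ell(\alpha)$ of $\tg'$. If $o\in\tg$ is the foot of the common perpendicular, then
$$
\sinh d(x,\tg')=\sinh d(\tg,\tg')\cosh d(x,o)\qquad(x\in\tg).
$$
One of our two points is at least $(m-1)c_2/2$ from $o$. Thus
\begin{equation}\label{eq:class}
d(\tg,\tg')\le C_1e^{-c_2m/2},
\end{equation}
where $C_1$ depends only on $X$.

Put $B=4D/c_2$. Choose integers $2=M_0<M_1<\dots<M_{J+1}=M_*$ such that
$$
\frac{JB}{M_{k+1}}\le\frac{c_1}{2M_k}\qquad(0\le k\le J).
$$
One of the $J+1$ disjoint intervals $[BL/M_{k+1},BL/M_k)$ contains the size of no class. For this $k$, put $M=M_k$, and call an arc \emph{rare} if its class has fewer than $BL/M$ members. The number of rare arcs is at most
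$$
\frac{JBL}{M_{k+1}}\le\frac n{2M}.
$$
Take $L$ so large that $n\ge M_*$ and $\ell(\alpha)\le L/M_*$. Among the $n$ cyclic blocks of $M$ consecutive arcs of $\alpha$, at most $n/2$ contain a rare arc. Any other block lifts to an $M$-comb. By \eqref{eq:class}, its gap is at most $C_1e^{-2DL/M}$, which is at most $e^{-DL/M}$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complement}]
By Lemma~\ref{lem:special} we may assume that $X$ is $\fa$-bounded. Take $D$ from Proposition~\ref{prop:local}, then take $M_*$ and $L_*$ from Lemma~\ref{lem:comb}, and put $N=\max_{M\le M_*}N(\fa,M)$. Every curve of length $L\ge\max\{L_*,N\}$ has at most $N$ return times in $[-L/M_*^2,L/M_*^2]$. By Lemma~\ref{lem:global}, at most $2M_*^2N\cdot\#\Isom(X)$ such curves share a complement. There are only finitely many shorter curves.
\end{proof}

\subsection{Uniformity in complexity one}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
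Apply Lemma~\ref{lem:special}, unless $X$ has integer traces, and replace $W$ by the cover of $X$ with the same fundamental group. It then suffices to bound $m=m_W(L)$ in terms of $\fa$ alone, for every $\fa$-bounded one-holed torus or four-holed sphere $W$. Take $D$ from Proposition~\ref{prop:local}, put $M=\lceil8D\rceil$, and suppose that $m$ is large in terms of $\fa$.

In both topological types the curves are indexed by primitive vectors $w\in\Z^2$ up to sign, and $\gamma_u$ meets $\gamma_v$ at least $|\det(u,v)|$ times. Put $\|kw\|=|k|\,\ell(\gamma_w)$ for $k\in\Q$. For independent $u,v\in\Z^2$, smoothing all crossings of the corresponding multicurves in the same sense produces the multicurve of $u+v$. Rounding the corners gives $\|u+v\|<\|u\|+\|v\|$. This is the argument of McShane--Rivin \cite{MR}; for the sphere, the smoothing is checked on its double cover by a torus, branched at the four holes. Hence $\|\cdot\|$ is a norm on $\Q^2$, and a line contains at most two points of norm $L$.

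Let $u$ be a shortest nonzero vector of $\Z^2$, and let $v$ be a shortest vector completing it to a basis. Suppose $w=au+bv$ with $b\ge1$. Comparing $a/b$ with the nearest integer gives
$$
\|w\|\ge b\bigl(\|v\|-\|u\|/2\bigr)\ge b\|v\|/2 .
$$
Each value of $b\geq 1$ accounts for at most two curves of length $L$, and $b=0$ for at most one. Thus $m\le1+4L/\|v\|$, that is,
\begin{equation}\label{eq:shortbasis}
\|u\|\le\|v\|\le\frac{4L}{m-1}.
\end{equation}
This has three consequences.

First, $L$ is large. Indeed, Northcott's theorem leaves only finitely many possible traces with translation length at most $1$. So $\|u\|$ has a positive lower bound depending only on $\fa$.

Second, the holes are short. The curves $\gamma_u$ and $\gamma_v$ cut $W$ into once-holed discs, so each peripheral geodesic has length at most $2\|u\|+2\|v\|\le L/10$.

Third, every curve $\gamma=\gamma_{au+bv}$ of length $L$ has an $M$-comb. Indeed,
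$$
\max\{|a|,|b|\}\ge\frac{L}{2\|v\|}\ge\frac{m-1}8\ge M .
$$
So one of $\gamma_u,\gamma_v$ meets $\gamma$ at least $M$ times, and it has length at most $L/M$ by \eqref{eq:shortbasis}. A segment of one of its lifts is the required comb.

The distance $d$ between consecutive lifts in this comb is the length of a simple orthogeodesic from $\gamma$ to $\gamma$ in a pair of pants of $W_\gamma$. We use the formula for right-angled pentagons \cite[Chapter 2]{Bus}, counting a cusp as a hole of length $0$. For a torus whose hole has length $c$,
$$
\sinh(d/2)\sinh(L/2)=\cosh(c/4).
$$
For a sphere, if the two holes in the pair of pants have lengths $c$ and $c'$, then
$$
\sinh(d/2)\sinh x=\cosh(c/2),\qquad\sinh(d/2)\sinh x'=\cosh(c'/2),\qquad x+x'=L/2 .
$$
In both cases $\sinh(d/2)\le\cosh(L/20)/\sinh(L/4)$. Since $L$ is large, $d\le e^{-L/8}\le e^{-DL/M}$.

Proposition~\ref{prop:local} therefore applies to every curve of length $L$. The complement of such a curve is determined by the way it partitions the holes, so at most three isometry types occur. Lemma~\ref{lem:global} gives
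$$
m\le6M^2N(\fa,M)\cdot\#\Isom(W),
$$
and $\#\Isom(W)$ is bounded by an absolute constant.
\end{proof}

\subsection{Generalized Markoff equations}
Here the Laurent polynomial can be written down directly.

\begin{proof}[Proof of Theorem~\ref{thm:markoff}]
By symmetry it suffices to count the solutions with $1\le x,y\le z$ for a fixed $z$, which we take large in terms of $k_1,k_2,k_3$. Put
$$
\mu=3+k_1+k_2+k_3,\qquad t=\mu z-k_3=\lambda+\lambda^{-1},\qquad\Delta=\lambda-\lambda^{-1}.
$$
Then $F=\Q(\lambda)$ is a real quadratic field, and \eqref{eq:markoff} becomes the conic
$$
x^2+y^2-txy+k_2zx+k_1zy+z^2=0 .
$$
Its center is
$$
(x_0,y_0)=\frac z{t^2-4}\,(2k_2+tk_1,\ 2k_1+tk_2).
$$
To a solution attach $\eta=\bigl((y-y_0)-\lambda^{-1}(x-x_0)\bigr)/\Delta\in F$. Distinct solutions give distinct $\eta$. If $\eta'$ denotes the Galois conjugate, then $\eta+\eta'=x-x_0$, and the equation of the conic says that
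$$
\eta\eta'=\Xi,\qquad\text{where}\qquad
\Xi=\frac{z^2\,(t^2-4+k_1^2+k_2^2+k_1k_2t)}{(t^2-4)^2}.
$$
So $f(\eta)=\eta+x_0+\Xi\eta^{-1}$ takes the integer value $x$ at $\eta$.

Each $\Delta^3\eta$ is an algebraic integer of height $O(\log z)$. Its norm is the nonzero integer $-(t^2-4)^3\Xi$, which does not depend on the solution. Quotients of two numbers $\eta$ have norm $1$. Taking for $\Sigma$ the primes dividing $(t^2-4)^4\Xi$, we see that the numbers $\eta$ form a $C_0\log z$-admissible set over $\Q$. The constant $C_0$ is absolute once $z\ge\mu$.

Apply Proposition~\ref{prop:interp} with $K=\Q$, $q=1$ and $\epsilon=1/(2C_0)$, obtaining an absolute constant $N$. If there are at least $N$ solutions, then summing over the finite places shows that the denominator of $\Xi$ is at most $z^{1/2}$. Thus either $\Xi=\mu^{-2}$ or
$$
|\Xi-\mu^{-2}|\ge\mu^{-2}z^{-1/2}.
$$
As a rational function of $z$, however, $\Xi$ tends to $\mu^{-2}$ at infinity, and it is not constant because it has a pole at $t=2$. For large $z$ we therefore have $0<|\Xi-\mu^{-2}|=O_\mu(1/z)$, a contradiction. Hence $C=3N$ works.
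\end{proof}

\section{Further directions and generalizations}\label{sec:further}

Two parts of Rivin's conjecture remain open. The first is finiteness in complexity at least two. By Theorem~\ref{thm:complement}, it is now equivalent to a bound on the number of isometry types of $X_\gamma$ among curves of a given length. An intermediate problem is to bound the number of pants decompositions with prescribed cuff lengths. There the return times form a subset of a torus of higher dimension. They might lie on a proper subvariety, in which case interpolation no longer recovers the extreme coefficients.

The second is uniformity in the metric. The constant in Theorem~\ref{thm:length} depends only on $\fa$, but the number field enters through both Theorem~\ref{thm:jri} and Liouville's inequality. A single constant for all once-punctured tori, as Schmutz Schaller's conjecture predicts, would require control over trace fields of unbounded degree.

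\end{document}
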